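\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{remark}{Remark}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{fact}{Fact}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\C{{\mathbb C}}
\def\le{\leqslant}
\def\ge{\geqslant}
\newcommand{\htop}{h_{\rm top}}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\inte}{int}

\begin{document}
\title[Butterflies in dimension three]{Butterflies fly in dimension three, but not along Reeb flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A transitive smooth surface diffeomorphism with positive entropy has a unique measure of maximal entropy. We show that this fails for flows in dimension three: there are topologically mixing, volume-preserving flows without singularities which have any prescribed finite number of ergodic measures of maximal entropy. In the opposite direction, we prove that uniqueness holds for every transitive Reeb flow with positive entropy.
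\end{abstract}

\maketitle

\section{Introduction}

\subsection{General background}
This paper is about the link between the irreducibility of a system and the uniqueness of its equilibrium. How strong the link is depends on the category in which one works.

In Symbolic Dynamics it depends on the potential. An irreducible subshift of finite type has one equilibrium state for a H\"older potential, but may have several for a continuous one \cite{hofbauer}. Leplaideur \cite{leplaideur} found a mechanism in which the coexisting states have positive entropy. His shift is a \emph{butterfly}: two symmetric subsystems, which we call the wings, are attached to a body that makes the whole irreducible. Inducing on a cylinder of the body shows that, at low temperature, no equilibrium state charges it. Each wing then carries its own equilibrium.

\medskip
In Smooth Dynamics it depends on the dimension. Buzzi, Crovisier and Sarig \cite{bcs} proved that a $C^\infty$ surface diffeomorphism with positive entropy has finitely many ergodic measures of maximal entropy, and exactly one if it is transitive. Lin and Tian \cite{lin-tian} recently showed that a transitive one has at most one in class $C^{1+\alpha}$. On the other hand, mixing diffeomorphisms of $\T^3$ may have two \cite{rhrhtu-mme}, and so may transitive flows in dimension four.

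\medskip
Flows without singularities in dimension three lie between these cases, and much of the surface theory has been extended to them. When the entropy is positive, the ergodic measures of maximal entropy are at most countably many (Lima and Sarig \cite{lima-sarig}). There is at most one in each homoclinic class (Buzzi, Crovisier and Lima \cite{bcl}), and there are finitely many if the flow is $C^\infty$ (Zang \cite{zang}). This leaves the other half of the theorem of \cite{bcs}:
\begin{quote}
\emph{Does a transitive $C^\infty$ flow without singularities on a closed $3$-manifold, with positive entropy, have a unique measure of maximal entropy?}
\end{quote}
The answer is yes for Anosov flows \cite{bowen}, and for geodesic flows of surfaces of higher genus with nonpositive curvature \cite{knieper} or without conjugate points \cite{ckw}. The strongest result we know is due to Lima, Obata and Poletti \cite{lop}, who treat all transitive geodesic flows of closed orientable surfaces. To our knowledge the question was open for general flows, and also for Reeb flows. We answer it in both cases.

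\subsection{General settings}
Throughout, $M$ is a closed connected $3$-manifold and $\T=\R/\Z$. A \emph{flow} is generated by a $C^\infty$ vector field without zeros. Its entropies are those of its time-one map. A \emph{measure of maximal entropy} is an invariant probability $\mu$ with $h_\mu(\phi)=\htop(\phi)$. A \emph{volume} is a measure with a smooth positive density.

A flow $\phi$ is \emph{transitive} if, for all nonempty open sets $U$ and $V$, we have $\phi^t(U)\cap V\ne\emptyset$ for some $t>0$. It is \emph{topologically mixing} if this holds for all large $t$.

A \emph{contact form} is a smooth $1$-form $\lambda$ such that $\lambda\wedge d\lambda$ never vanishes. Its \emph{Reeb flow} is generated by the vector field $X$ with $\lambda(X)=1$ and $d\lambda(X,\cdot)=0$. It preserves $\lambda$, hence the plane field $\xi=\ker\lambda$ and a volume. Geodesic flows of Riemannian and Finsler surfaces are Reeb flows.

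A \emph{transverse disc} is a smoothly embedded closed disc transverse to the flow. A \emph{horseshoe} is a transitive, locally maximal hyperbolic set of topological dimension one which is not a closed orbit. We write $W^s(x)$ and $W^u(x)$ for the weak stable and unstable manifolds, which are surfaces.

\begin{definition}
Two hyperbolic ergodic measures $\mu$ and $\nu$ of saddle type are \emph{homoclinically related} if, for $\mu$-a.e.\ $x$ and $\nu$-a.e.\ $y$, $W^u(x)$ has a transverse intersection with $W^s(y)$ and $W^u(y)$ has one with $W^s(x)$.
\end{definition}

We identify a closed orbit with its invariant probability.

\subsection{Results}
Our first result gives a negative answer to the question above.

\medskip\noindent
{\bf Theorem A.}\\
{\it Let $\psi$ be a transitive flow on $M$, let $O\subset M$ be a nonempty open set and let $k\ge1$. There is a flow $\phi$, whose vector field equals that of $\psi$ outside $O$, such that
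\begin{enumerate}
\item $\htop(\phi)>0$ and $\phi$ has exactly $k$ ergodic measures of maximal entropy,
\item $\phi$ is topologically mixing,
\item if $\psi$ preserves an ergodic volume, then so does $\phi$.
\end{enumerate}}

\medskip
One may take for $\psi$ an irrational linear flow on $\T^3$, or the geodesic flow of a hyperbolic surface. By \cite{zang}, $k$ cannot be infinite.

The flow $\phi$ is a butterfly, and as in \cite{leplaideur} we study it by inducing on the body. There, a potential makes the passages between the wings too expensive. Here there is no potential, and the symmetry of the wings plays its role. An orbit which has followed the first wing must follow the same itinerary backwards along the second. The passage thus takes time but leaves no trace on the induced map, and the body gains no entropy from the wings. To realize this we use the mirror construction of Wilson's plugs \cite{wilson}, of which G.~Kuperberg \cite{kuperberg} gave volume-preserving versions.

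\medskip
So an invariant volume does not restore uniqueness. Our second result says that an invariant contact form does.

\medskip\noindent
{\bf Theorem B.}\\
{\it Let $\phi$ be a transitive Reeb flow on $M$. Then any two ergodic measures with positive entropy are homoclinically related. If $\htop(\phi)>0$, there is exactly one measure of maximal entropy.}

\medskip
This contains the uniqueness theorem of \cite{lop}, and also covers Finsler and non-orientable surfaces. The usual way to reduce a flow to a surface map is a Birkhoff section. Such sections exist for generic Reeb flows \cite{cdhr,cm}, but we know of no proof that they always do. We use none, and we assume no nondegeneracy.

The new tool is Proposition \ref{prop-bounded}: the transit time between two discs of small area cannot blow up along an arc. It is reminiscent of the theorem of Eliashberg and Hofer \cite{eh} on trapped Reeb orbits in $\R^3$, but its proof is different. It allows us to run for flows the argument with stable and unstable quadrilaterals of \cite{rhrhtu-srb,bcs}.

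\subsection{Overview of the paper}
The results that we quote are stated as Facts in Appendix \ref{sec-facts}.

Section \ref{sec-plug} builds the two wings inside a box. Section \ref{sec-body} inserts the box in a flow, bounds the entropy of the measures which charge the body, and concludes the proof of Theorem A.

Section \ref{sec-reeb} proves Theorem B and can be read independently. The point to keep in mind is that, for a Reeb flow, a transit time is an area counted with winding numbers, while winding numbers grow at most linearly with time.

\section{The butterfly in a box}\label{sec-plug}

\subsection{The first wing}
The wing comes from a falling particle which receives one kick per unit of time. Set $\delta=1/100$ and $J=[-\delta,\delta]$. Fix a smooth function $G:\R\to[-2,1/10]$ such that
\begin{itemize}
\item $G\le-1$ outside $J$, and $b:=G+1$ has compact support and zero integral,
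\item $G^{-1}([-4\delta,4\delta])$ consists of two disjoint intervals $J_0$ and $J_1$, each mapped affinely onto $[-4\delta,4\delta]$ with slope $\pm100$.
\end{itemize}
Thus $b$ has a steep bump inside $J$ and a shallow dip elsewhere. Consider the equation
\begin{equation}\label{equ-ball}
q_{n+1}-2q_n+q_{n-1}=G(q_n),\qquad n\in\Z.
\end{equation}
We solve it by the anti-integrable method of \cite{aubry}.

\begin{lemma}\label{lem-ball}
For each $\omega\in\{0,1\}^\Z$, Equation \eqref{equ-ball} has exactly one solution with $q_n\in J_{\omega_n}$ for all $n$. It has no other bounded solution. If $\omega_n=\omega'_n$ for $|n|\le N$, then the corresponding solutions satisfy $|q_n-q'_n|\le25^{-N}$ for $|n|\le1$.
\end{lemma}
\begin{proof}
Let $(q_n)$ be a bounded solution, with infimum $m$. If $m<-\delta$, choose $n$ with $q_n<\min(-\delta,m+1/2)$. Then $q_{n+1}+q_{n-1}\le2q_n-1<2m$, which is absurd. So $m\ge-\delta$.

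If $q_n>\delta$, then \eqref{equ-ball} gives $q_n\ge1/2-\delta$. If $q_n\in J$, it gives $q_{n\pm1}\le3\delta+1/10<1/2-\delta$, hence $q_{n\pm1}\in J$. Some term lies in $J$, because a sequence whose second differences are all $\le-1$ is unbounded. So all terms lie in $J$. Then $|G(q_n)|\le4\delta$, that is $q_n\in J_0\cup J_1$.

The solutions with itinerary $\omega$ are the fixed points of the map
$$(q_n)_n\longmapsto\big((G|_{J_{\omega_n}})^{-1}(q_{n+1}-2q_n+q_{n-1})\big)_n$$
of $J^\Z$ into itself. It contracts the supremum distance by $1/25$, so it has exactly one fixed point. Finally, $d_j:=\max_{|n|\le j}|q_n-q'_n|$ satisfies $d_j\le d_{j+1}/25$ for $j\le N$, and $d_{N+1}\le1$.
\end{proof}

\begin{lemma}\label{lem-wing}
There are an annulus $A=[-\ell,\ell]\times\T$ and a smooth divergence-free vector field $Y$ without zeros on $A\times[-1,0]$ such that
\begin{enumerate}
\item $Y=\partial_z$ near the boundary, where $z$ is the last coordinate,
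\item the union $\Lambda^-$ of the full orbits contained in $A\times[-1,0]$ has zero volume,
\item the flow on $\Lambda^-$ is a suspension of the full $2$-shift with constant roof.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $B$ be the compactly supported primitive of $b$, and choose $R$ with $\operatorname{supp}B\subset(-R,R)$. Let $\chi:\R\to[0,1]$ be smooth, compactly supported, and equal to $1$ on $[-2R-4,2R+4]$. On $\R^2$ consider the divergence-free fields
$$Y_0=p\,\partial_q-\partial_p,\qquad Y_1=\chi(p)b(q)\,\partial_p-\chi'(p)B(q)\,\partial_q.$$
The flow of $Y_0$ is $F^t(q,p)=(q+tp-t^2/2,\,p-t)$. The time-one map $\kappa$ of $Y_1$ is the identity for $|q|\ge R$, changes $p$ by at most $2$, and equals $(q,p+b(q))$ for $|p|\le2R+2$. Set
$$g=F^1\circ\kappa,\qquad g_0(q,p)=F^1(q,p+b(q)).$$

These two maps have the same bounded orbits. Indeed, let $|q|<R$. If $p<-2R-2$, the image of $(q,p)$ under either map lies in $\{q<-R,\ p<0\}$, and from there the orbit falls freely to infinity. If $p>2R+2$, the preimage lies in $\{q<-R,\ p>0\}$, and the backward orbit goes to infinity. So a bounded orbit of either map only visits points where $g=g_0$.

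The orbits of $g_0$ are the solutions of \eqref{equ-ball}, with $p_n=q_n-q_{n-1}-1/2$. By Lemma \ref{lem-ball}, the restriction of $g$ to the set $K$ of bounded orbits is conjugate to the full $2$-shift. Moreover $K$ is covered by $2^{2N+1}$ sets of diameter $O(25^{-N})$, so it has zero area.

Let $\eta:[0,1]\to[0,1]$ be smooth, equal to $0$ near $0$ and to $1$ near $1$. On $\R^2\times\T$ set
$$Y=\partial_\theta+Y_0+\eta'(\theta)\,F^\theta_*Y_1,\qquad 0\le\theta\le1.$$
This field is smooth, divergence-free and without zeros, and its return map to $\{\theta=0\}$ is $g$. In the volume-preserving coordinates
$$(y,\vartheta,z)=(q+p^2/2,\ \theta+p,\ -p)\in\R\times\T\times\R$$
we have $\partial_\theta+Y_0=\partial_z$. So, for $\ell$ large, $Y=\partial_z$ outside a compact subset of the interior of $A\times[-\ell,\ell]$. The full orbits contained in this box are exactly the bounded orbits, and they form the suspension of $K$. It remains to make an affine change of $z$ and to multiply $Y$ by a constant.
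\end{proof}

\subsection{The second wing}
Let $\sigma(a,z)=(a,-z)$. Extend $Y$ to $P:=A\times[-1,1]$ by the rule $\sigma_*Y=-Y$. The extension is smooth, divergence-free and without zeros. It equals $\partial_z$ near $\partial P$ and near $\{z=0\}$. The \emph{wings} are $\Lambda^-$ and $\Lambda^+:=\sigma(\Lambda^-)$.

Let $A_\infty$ be the set of $a\in A$ such that the orbit entering at $(a,-1)$ never leaves $P$.

\begin{proposition}\label{prop-plug}
The following hold.
\begin{enumerate}
\item If $a\notin A_\infty$, the orbit entering at $(a,-1)$ leaves at $(a,1)$.
\item Every invariant probability carried by $P$ is carried by $\Lambda^-\cup\Lambda^+$.
\item Almost every point of $P$ leaves $P$ in both time directions.
\item The set $A_\infty$ has zero area and is not empty.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Such an orbit $x(u)$ reaches $\{z=0\}$ at some time $u_0$. The curve $u\mapsto\sigma(x(2u_0-u))$ is an orbit through the same point at time $u_0$. Hence $x(2u_0)=\sigma(x(0))$.

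(2) The surface $\{z=0\}$ is only crossed upwards. So a recurrent orbit stays in one half of $P$, and lies in a wing.

(3) Let $Z$ be the compact set of points whose forward orbit stays in the lower half. Its forward images decrease to $\Lambda^-$ and all have the same volume. So $Z$ is null. The same holds for backward orbits, and for the upper half. A half-orbit which stays in $P$ eventually enters one of these four null sets.

(4) A thin flow box over $A_\infty\times\{-1\}$ is null by (3), so $A_\infty$ has zero area. If $A_\infty$ were empty, the orbit segments which cross $P$ would form a compact set. By (3) this set would be $P$, but it misses the wings.
\end{proof}

\section{Inducing on the body. End of the proof of Theorem A}\label{sec-body}

\subsection{Insertion of the boxes}
As $\psi$ is transitive, the points whose two half-orbits are dense form a residual set. Pick such a point $x_*\in O$. Choose a flow box $D\times[-3,1]\subset O$, with $x_*\in\inte D\times\{-1\}$, in which the vector field of $\psi$ is $c\,\partial_z$ for a constant $c>0$. If $\psi$ preserves an ergodic volume, we choose the coordinates on $D$ so that this volume is the standard one in the box.

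Embed $k$ disjoint copies $A_1,\dots,A_k$ of $A$ in $\inte D$, as small round annuli with constant Jacobian. We place $A_1$ so that $x_*$ corresponds to a point of $A_\infty$. Set
$$\Pi=\bigcup_iA_i\times[-1,1],\qquad\Sigma=\bigcup_iA_i\times\{-1\}.$$
The \emph{body} is $M\setminus\Pi$. On each component of $\Pi$ replace $c\,\partial_z$ by $cY$. This creates $2k$ disjoint wings $\Lambda_i^\pm$.

Fix $h>2\htop(\psi)$. We multiply the new vector field by a smooth positive function $\rho$, which equals $1$ outside a compact subset of $\inte\Pi$ and is constant on each wing. We choose the constants so that the resulting flow $\phi$ satisfies
\begin{equation}\label{equ-wings}
\htop(\phi|_{\Lambda_i^-})=h,\qquad\htop(\phi|_{\Lambda_i^+})=h/2\qquad(1\le i\le k).
\end{equation}

The flow $\psi$ crosses $\Pi$ in time $\tau_0=2/c$. Let $\tau:\Sigma\to(0,+\infty]$ be the time that $\phi$ takes. By continuity of the flow and transversality at the exit, $\tau$ is continuous. It equals $\tau_0$ near $\partial\Sigma$. By Proposition \ref{prop-plug} it is finite almost everywhere, and where it is finite the two flows leave $\Pi$ at the same point. Finally $\tau(x_*)=+\infty$.

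\subsection{Measures which give weight to the body}

\begin{lemma}\label{lem-body}
If $\mu$ is an ergodic measure of $\phi$ which is not carried by a wing, then $h_\mu(\phi)\le2\htop(\psi)$.
\end{lemma}
\begin{proof}
By Proposition \ref{prop-plug}(2), $\mu(\Pi)<1$. If $\mu(\Pi)=0$, the two flows agree $\mu$-almost everywhere and there is nothing to prove.

Otherwise almost every orbit enters and leaves $\Pi$ infinitely often. By Fact \ref{fact-abramov}, $\mu$ is the suspension of a probability $\nu$ on $\Sigma$, invariant under the first return map $g$ of $\phi$. Since $\tau$ is finite $\nu$-almost everywhere, $g$ is also the first return map of $\psi$ there. The two return times are related by
$$r_\phi=r_\psi-\tau_0+\tau.$$
Before it returns to $\Sigma$, an orbit crosses $D\times[-3,-1]$, which takes time $\tau_0$. Hence $r_\psi-\tau_0\ge\tau_0$, and $r_\psi\le2r_\phi$. In particular $r_\psi$ is $\nu$-integrable, and $\nu$ can be suspended to a $\psi$-invariant probability $\mu'$. By Abramov's formula,
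$$h_\mu(\phi)=\frac{h_\nu(g)}{\int r_\phi\,d\nu}\le\frac{2h_\nu(g)}{\int r_\psi\,d\nu}=2h_{\mu'}(\psi)\le2\htop(\psi).\qedhere$$
\end{proof}

\subsection{End of the proof of Theorem A}

\subsubsection{Number of measures of maximal entropy}
By Lemma \ref{lem-body} and \eqref{equ-wings}, $\htop(\phi)=h$, and an ergodic measure with entropy $h$ is carried by some $\Lambda_i^-$. Each of these $k$ sets is a suspension of the full shift with constant roof, so it carries exactly one such measure.

\subsubsection{Topological mixing}
Let $U$ and $V$ be nonempty open sets. By Proposition \ref{prop-plug}(3), after moving them by $\phi$ and shrinking them, we may assume that they lie in the body. Choose $u,v>0$ and a small ball $N$ around $x_*$ such that $\psi^{-u}(N)\subset U$ and $\psi^v(N)\subset V$. For $x\in N$ set
$$E(x)=u+v+\sum_y\big(\tau(y)-\tau_0\big),$$
where $y$ runs over the successive intersections of the segment $\psi^{[-u,v]}(x)$ with $\Sigma$. If $E(x)$ is finite, then $\phi^{E(x)}(\psi^{-u}x)=\psi^vx$.

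The function $\tau-\tau_0$ is continuous and vanishes near $\partial\Sigma$, so $E:N\to(0,+\infty]$ is continuous. It is finite almost everywhere, and $E(x_*)=+\infty$. As $N$ is connected, $E$ takes every large value. Hence $\phi^t(U)\cap V\ne\emptyset$ for all large $t$.

\subsubsection{Ergodicity of the volume}
Suppose that $\psi$ preserves the ergodic volume $m$. Then $\phi$ preserves $\rho^{-1}m$. Almost every $\psi$-orbit avoids the null set $\{\tau=+\infty\}$. So, for almost every point of the body, the $\phi$-orbit and the $\psi$-orbit have the same trace on the body. Therefore a $\phi$-invariant set is null or conull in the body. By Proposition \ref{prop-plug}(3), it is null or conull in $M$. This proves Theorem A.

\begin{remark}
These flows also have phase transitions for smooth potentials. Take $k=1$ and an irrational linear flow $\psi$ on $\T^3$. Let $f\le0$ be smooth, equal to $-1$ on $\Lambda_1^-$ and to $0$ on $\Lambda_1^+$. By Lemma \ref{lem-body}, the pressure of $\beta f$ is $\max(h-\beta,h/2)$ for $\beta\ge0$. At $\beta=h/2$, two equilibrium states with positive entropy coexist.
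$\blacksquare$\end{remark}

\section{Proof of Theorem B}\label{sec-reeb}

Now $\phi$ is the Reeb flow of a contact form $\lambda$. We orient $\xi$ by $d\lambda$ and view it as a complex line bundle. Let $\pi_\xi:TM\to\xi$ be the projection along $X$. It commutes with $D\phi^t$. On a transverse disc $D$ the form $d\lambda$ is an area form, and we write $|D|$ for the total area.

\subsection{Rotation of the linearized flow}

\begin{lemma}\label{lem-angle}
There are a finite union $L$ of closed orbits, an integer $m\ge1$, a constant $C>0$, and a smooth map $\Theta$ from the nonzero vectors of $\xi|_{M\setminus L}$ to $\R/2\pi\Z$, such that
\begin{enumerate}
\item $\Theta(v)$ depends only on the half-line spanned by $v$, and $\Theta$ has degree $m$ on each circle of half-lines,
\item $\big|\frac d{dt}\Theta(D\phi^tv)\big|\le mC$ for all $v$ and $t$.
\end{enumerate}
\end{lemma}
\begin{proof}
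By Fact \ref{fact-taubes} there are closed orbits $\gamma_i$ and integers $n_i$ and $m\ge1$ such that $m\,c_1(\xi)$ is Poincar\'e dual to $\sum n_i[\gamma_i]$. Let $L=\bigcup\gamma_i$. Choose disjoint tubular neighbourhoods of the $\gamma_i$, each with a positively oriented complex normal coordinate $\zeta$.

Glue the trivial line bundles over these tubes and over $M\setminus L$ by the functions $(\zeta/|\zeta|)^{n_i}$. The resulting bundle has Chern class $m\,c_1(\xi)$, so it is isomorphic to $\xi^{\otimes m}$. Hence $\xi^{\otimes m}$ has a nonvanishing section $e$ over $M\setminus L$ which equals $(\zeta/|\zeta|)^{n_i}$ in a smooth trivialization over the $i$-th tube. Set $\Theta(v)=\arg(v^{\otimes m}/e)$. Property (1) is clear.

The linearized flow induces a smooth flow on the compact bundle of half-lines of $\xi$. This gives (2) over the complement of any neighbourhood of $L$. Over the $i$-th tube, $\Theta+n_i\arg\zeta$ extends smoothly across $\gamma_i$. Since $\gamma_i$ is an orbit, the derivative $X\cdot\zeta$ vanishes where $\zeta=0$. So $|X\cdot\arg\zeta|\le|X\cdot\zeta|/|\zeta|$ is bounded near $\gamma_i$, and (2) follows.
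\end{proof}

\subsection{Transit times between small discs}
The next lemma says that a simple arc cannot wind around a point unless its tangent turns. It uses Hopf's secant argument \cite{hopf}. Arguments along arcs are continuous real determinations, and $\osc$ stands for maximum minus minimum. An arc is \emph{regular} if its derivative never vanishes.

\begin{lemma}\label{lem-hopf}
Let $\gamma$ be an injective regular smooth arc in $\C$, defined on a compact interval, and let $z$ be a point not on $\gamma$. Then
$$\osc\,\arg(\gamma-z)\le\osc\,\arg\gamma'+\pi.$$
\end{lemma}
\begin{proof}
Let $\Gamma$ be a continuous logarithm of $\gamma-z$, and let $\theta=\operatorname{Im}\Gamma$. The arc $\Gamma$ is injective and regular, and $\arg\gamma'=\theta+\arg\Gamma'$. Let $\theta$ be minimal at $s_0$ and maximal at $s_1$. We may assume that $s_0\ne s_1$ and, reversing the parameter if necessary, that $s_0<s_1$.

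On the triangle $s_0\le u\le u'\le s_1$, set
$$S(u,u')=\frac{\Gamma(u')-\Gamma(u)}{u'-u},\qquad S(u,u)=\Gamma'(u).$$
This function is continuous and never zero, so it has a continuous argument. On the two sides $u=s_0$ and $u'=s_1$ we have $\operatorname{Im}S\ge0$. These sides join $(s_0,s_0)$ to $(s_1,s_1)$. Hence $|\arg\Gamma'(s_1)-\arg\Gamma'(s_0)|\le\pi$, which gives the result.
\end{proof}

We set $a_0=\pi/C$, with $C$ as in Lemma \ref{lem-angle}.

\begin{proposition}\label{prop-bounded}
Let $D$ and $D'$ be transverse discs disjoint from $L$, with $|D'|<a_0$. Let $c:[0,1]\to D$ be a regular smooth arc and let $0<s_*\le1$. Let $t:[0,s_*)\to\R$ be a smooth function such that
$$\gamma(s):=\phi^{t(s)}(c(s))$$
lies in $D'$ for every $s$. If $\gamma$ is injective, then $t$ is bounded.
\end{proposition}
\begin{proof}
We identify $D'$ with the unit disc of $\C$, in such a way that $d\lambda$ is positive. Set $T(s)=\max_{[0,s]}|t|$. The terms $O(1)$ below may depend on $D$, $D'$, $c$ and $t(0)$, but not on $s$.

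We have $\gamma'=D\phi^{t}c'+t'X$. Applying $\lambda$ and $\pi_\xi$ gives
\begin{equation}\label{equ-action}
t(s)=\int_{\gamma|_{[0,s]}}\lambda+O(1),\qquad\pi_\xi\gamma'(s)=D\phi^{t(s)}\pi_\xi c'(s).
\end{equation}
In particular $\gamma$ is regular.

\emph{The tangent turns slowly.} The set $L$ is invariant, so orbits through $D$ avoid it. The map
$$(s,u)\longmapsto\Theta\big(D\phi^{ut(s)}\pi_\xi c'(s)\big)$$
is thus defined and continuous on $[0,s_*)\times[0,1]$, and we lift it to $\R$. For $u=0$ the lift is bounded, because $c$ is regular on the closed interval. By Lemma \ref{lem-angle}(2), the lift of $\Theta(\pi_\xi\gamma'(s))$ obtained for $u=1$ is at most $mC|t(s)|+O(1)$ in absolute value.

On the unit tangent bundle of $D'$, the map $v\mapsto\Theta(\pi_\xi v)-m\arg v$ has degree zero on the fibres. So it has a continuous real lift, which is bounded. We deduce that $|\arg\gamma'(s)|\le C|t(s)|+O(1)$, and then
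$$\osc_{[0,s]}\,\arg\gamma'\le2C\,T(s)+O(1).$$

\emph{The time is an area.} Close the arc $\gamma|_{[0,s]}$ by a straight segment, and let $w_s(z)$ be the winding number of this loop around $z$. By Lemma \ref{lem-hopf}, for every $z$ not on the loop,
$$|w_s(z)|\le\frac C\pi\,T(s)+O(1),$$
uniformly in $z$. The integral of $\lambda$ on the segment is $O(1)$. So \eqref{equ-action} and Stokes' formula give
$$|t(s)|\le\Big|\int_{D'}w_s\,d\lambda\Big|+O(1)\le\frac{|D'|}{a_0}\,T(s)+O(1).$$
Taking the maximum over $[0,s]$ we get $(1-|D'|/a_0)\,T(s)\le O(1)$.
\end{proof}

We shall use this in the following way. Let $D$, $D'$ and $c$ be as in the proposition, with $D\cap D'=\emptyset$. Let $Q\subset\inte D'$ be compact, and suppose that $\phi^{t_0}(c(0))\in\inte Q$ for some $t_0>0$. Interiors and boundaries are taken in the disc. By the implicit function theorem there is a maximal $s_*\in(0,1]$ with a smooth function $t$ on $[0,s_*)$ such that $t(0)=t_0$ and $\gamma(s)=\phi^{t(s)}(c(s))\in\inte Q$. We call $\gamma$ the \emph{image of $c$ in $Q$}.

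\begin{lemma}\label{lem-exit}
If $\gamma$ is injective, then $t$ extends to a smooth positive function on $[0,s_*]$, and either $s_*=1$ or $\gamma(s_*)\in\partial Q$.
\end{lemma}
\begin{proof}
By Proposition \ref{prop-bounded}, $t(s)$ has a finite accumulation value $t_*$ as $s\to s_*$. We have $\phi^{t_*}(c(s_*))\in Q\subset\inte D'$. Near $(s_*,t_*)$, the solutions of $\phi^t(c(s))\in D'$ form the graph of a smooth function of $s$. This function agrees with $t$ at some parameter close to $s_*$, hence at all later ones by connectedness. This is the extension. It does not vanish since $D\cap D'=\emptyset$. The alternative follows from the maximality of $s_*$.
\end{proof}

\subsection{From transitivity to transverse intersections}
From now on $\phi$ is transitive.

\begin{proposition}\label{prop-cross}
Let $\Lambda_1$ and $\Lambda_2$ be horseshoes. There are $x_1\in\Lambda_1$ and $x_2\in\Lambda_2$ such that $W^u(x_1)$ has a transverse intersection with $W^s(x_2)$.
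\end{proposition}
\begin{proof}
If the horseshoes meet, take for $x_1=x_2$ a common point. Otherwise they have disjoint neighbourhoods $N_1$ and $N_2$.

\emph{Step 1: quadrilaterals.} Choose a transverse disc $D_i\subset N_i$ centred at a point of $\Lambda_i\setminus L$, disjoint from $L$, and with $|D_i|<a_0$. Near its centre, the local stable and unstable manifolds of $\Lambda_i$ cut $D_i$ along two transverse Cantor families of smooth arcs, which we call leaves. We take these arcs so short that
\begin{equation}\label{equ-stay}
\begin{array}{l}
\text{the forward orbits of the stable leaves and}\\
\text{the backward orbits of the unstable leaves stay in }N_i.
\end{array}
\end{equation}

Only countably many leaves lie in a stable or unstable manifold of a closed orbit. Among the others, choose six stable and six unstable leaves forming a grid. The four outermost ones bound a closed quadrilateral $\wh Q_i\subset\inte D_i$. The four innermost ones bound a closed quadrilateral $Q_i\subset\inte\wh Q_i$. We write $\partial^s$ and $\partial^u$ for the unions of the closed stable and unstable sides.

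No orbit contains two points of the same side of $Q_i$. Indeed, an unstable side projects injectively, along the flow, into a strong unstable manifold of $\Lambda_i$. If an orbit contained two of its points, this manifold would be invariant under some $\phi^T$ with $T>0$. Since $\phi^{-T}$ contracts it, it would belong to the unstable manifold of a closed orbit. Stable sides are treated in the same way.

\emph{Step 2: the forward orbit of $\partial^uQ_1$ meets $Q_2$, or the backward orbit of $\partial^sQ_2$ meets $Q_1$.} Suppose not. Together with \eqref{equ-stay}, this means that
\begin{equation}\label{equ-absurd}
\text{no orbit segment from $Q_1$ to $Q_2$ starts in $\partial Q_1$ or ends in $\partial Q_2$.}
\end{equation}
Transitivity, applied to thin flow boxes over $\inte Q_1$ and $\inte Q_2$, gives $x\in Q_1$ and $t_0>0$ with $\phi^{t_0}(x)\in Q_2$. Replacing $x$ by the last point of $Q_1$ on this segment, we may assume that $\phi^u(x)\notin Q_1$ for $0<u\le t_0$.

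Let $c$ be a straight segment in $D_1$ which starts at $x$ and stops when it first meets $\partial Q_1$. Let $\gamma$ be its image in $Q_2$. By \eqref{equ-absurd}, the orbit segments from $c(s)$ to $\gamma(s)$ never meet $\partial Q_1$. So the number of their intersections with $Q_1$ is locally constant in $s$, hence constant. Therefore $c(s)$ is always the last visit to $Q_1$ before $\gamma(s)$, and $\gamma$ is injective. Both conclusions of Lemma \ref{lem-exit} now contradict \eqref{equ-absurd}.

\emph{Step 3: crossing.} The two cases of Step 2 are exchanged by reversing time and swapping the indices. Proposition \ref{prop-bounded} allows both signs of $t$, so we only treat the first case.

Let $c$ run along an unstable side of $Q_1$, from a point whose forward orbit meets $Q_2$ to a corner. This side lies in $W^u(x_1)$ for some $x_1\in\Lambda_1$. Let $\gamma$ be the image of $c$ in $\wh Q_2$, with $\gamma(0)\in Q_2$. It is injective by Step 1, so Lemma \ref{lem-exit} applies.

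The corner $c(1)$ lies on a stable leaf, and by \eqref{equ-stay} its forward orbit misses $\wh Q_2$. Thus $s_*<1$ and $\gamma(s_*)\in\partial\wh Q_2$. The backward orbit of $\gamma(s_*)$ meets $N_1$, so by \eqref{equ-stay} this point is not on an unstable side.

Hence $\gamma$ is a compact regular smooth arc of $W^u(x_1)\cap\wh Q_2$ which joins $Q_2$ to $\partial^s\wh Q_2$. It meets the second or the fifth stable leaf of the grid, and every stable leaf close enough to that one. By Fact \ref{fact-sard} it meets one of them transversally. This leaf lies in $W^s(x_2)$ for some $x_2\in\Lambda_2$.
\end{proof}

\subsection{End of the proof of Theorem B}
Let $\mu_1$ and $\mu_2$ be ergodic measures with positive entropy. By Fact \ref{fact-katok}, $\mu_i$ is homoclinically related to the closed orbits of a horseshoe $\Lambda_i$.

Closed orbits are dense in a horseshoe, and compact pieces of invariant manifolds depend continuously on the point in the $C^1$ topology. So in Proposition \ref{prop-cross} we may take $x_1$ and $x_2$ periodic. The same holds with the indices exchanged. The closed orbits of one horseshoe are all related to each other, so by the inclination lemma those of $\Lambda_1$ are related to those of $\Lambda_2$. By Fact \ref{fact-bcl}, $\mu_1$ and $\mu_2$ are homoclinically related.

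Suppose that $\htop(\phi)>0$. A measure of maximal entropy exists by Fact \ref{fact-newhouse}, and almost all ergodic components of such a measure have maximal entropy. By what precedes and Fact \ref{fact-bcl}, there is only one ergodic measure with this property. This proves Theorem B.

\appendix
\section{Quoted results}\label{sec-facts}

\subsection{Induced measures and entropy}

\begin{fact}[see \cite{abramov}]\label{fact-abramov}
Let $\Sigma$ be a compact surface transverse to a flow, with first return map $g$ and return time $r$. The ergodic probabilities for which almost every orbit meets $\Sigma$ are the suspensions of the ergodic $g$-invariant probabilities $\nu$ with $\int r\,d\nu<+\infty$. The entropy of the suspension is $h_\nu(g)/\int r\,d\nu$.
\end{fact}

\begin{fact}[\cite{newhouse}]\label{fact-newhouse}
A $C^\infty$ flow on a closed manifold has a measure of maximal entropy.
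\end{fact}

Newhouse's theorem gives such a measure for the time-one map, and one averages it along the flow.

\subsection{Homoclinic classes}
The next three facts concern $C^\infty$ flows without singularities on closed $3$-manifolds.

\begin{fact}\label{fact-katok}
An ergodic measure with positive entropy is hyperbolic of saddle type, and is homoclinically related to the closed orbits of some horseshoe.
\end{fact}

The first assertion follows from Ruelle's inequality \cite{ruelle}. The second is Katok's theorem \cite{katok} for flows. See \cite{lian-young}, and the coding of homoclinic classes by irreducible Markov flows in \cite{bcl}.

\begin{fact}[\cite{bcl}]\label{fact-bcl}
The homoclinic relation is an equivalence relation on hyperbolic ergodic measures of saddle type. Each class contains at most one measure of maximal entropy.
\end{fact}

\begin{fact}[{\cite[Section 4]{bcs}}]\label{fact-sard}
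Let $D$ be a small transverse disc through a horseshoe $\Lambda$. Let $\gamma\subset D$ be a compact regular $C^\infty$ arc which meets all the local stable leaves through a nonempty open subset of $\Lambda\cap D$. Then $\gamma$ meets one of them transversally.
\end{fact}

This is the dynamical Sard theorem, applied to the return map near $\Lambda$. The leaves tangent to $\gamma$ form a set of transverse Hausdorff dimension zero, whereas the leaves in the statement form a set of positive transverse dimension.

\subsection{Closed Reeb orbits and the Chern class}

\begin{fact}[\cite{taubes}]\label{fact-taubes}
For every contact form on $M$, some positive multiple of $c_1(\xi)$ is Poincar\'e dual to a finite integer combination of closed Reeb orbits.
\end{fact}

Indeed $c_1(\xi)$ is divisible by two. Taubes proves that, if $2e+c_1(\xi)$ is torsion, then $e\in H^2(M;\Z)$ is Poincar\'e dual to a combination of closed orbits with positive integer weights. When $c_1(\xi)$ is itself torsion, as for geodesic flows, this theorem is not needed and one may take $L=\emptyset$ in Lemma \ref{lem-angle}.

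\end{document}
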